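\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}
\title{Bounding flows for the SYK model:\\ absence of metastability at every temperature}
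\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Sachdev--Ye--Kitaev model coupled to a heat bath at an arbitrary fixed temperature. We prove that every state whose energy or Green's function differs from its equilibrium value loses free energy at an extensive rate. It follows that, from any initial state, even one that depends on the disorder, the Davies dynamics spends only a bounded amount of time with these observables out of equilibrium. It also follows that all metastable states have the thermal energy and Green's function, and that cooling cannot be trapped at an energy density above the ground state. The proof carries the method of bounding flows from classical spin glasses to interacting fermions. Its main tool is the retarded Kadanoff--Baym equation, which we show holds in operator norm, and so in all states at once.
\end{abstract}

\maketitle

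\section{Introduction}\label{sec:intro}

This paper concerns the dissipative dynamics of the Sachdev--Ye--Kitaev (SYK) model, at any temperature and from any initial state. We analyze it by adapting the bounding flows that Ben Arous, Gheissari and Jagannath \cite{BGJ} introduced for classical spin glasses.

Fix an even integer $q\geq 4$. For even $N$, let $\psi_1,\ldots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ with $\{\psi_i,\psi_j\}=2\delta_{ij}$. For $S\subset[N]$, let $\psi_S$ be the product of $(\psi_i)_{i\in S}$ in increasing order. The SYK Hamiltonian is
\begin{equation}\label{eq:H}
H=\sigma\sum_{|I|=q}g_I\Psi_I\,,\qquad \Psi_I=\ii^{q/2}\psi_I\,,\qquad \sigma^2=\frac{(q-1)!}{4N^{q-1}}\,,
\end{equation}
with i.i.d.\ standard Gaussian couplings $g_I$. Its extreme eigenvalues are of order $N$. We write $\cL X=[H,X]$ and $X(x)=e^{\ii x\cL}X$, so that $x$ is the time of the isolated system.

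The bath has inverse temperature $\beta>0$ and acts on each $\psi_i$ over a time window $\tau>0$. Set
\[
f_\tau(x)=\Big(\frac{2}{\pi\tau^2}\Big)^{1/4}e^{-x^2/\tau^2},\qquad X[\omega]=\frac1{\sqrt{2\pi}}\int f_\tau(x)e^{-\ii\omega x}X(x)\,dx\,,\qquad \gamma(\omega)=\frac1{1+e^{\beta\omega}}\,.
\]
With $A_{i,\omega}=\psi_i[\omega]$, the state (density matrix) evolves by $\dot\rho_t=\cD_{\beta,\tau}\rho_t$, where
\begin{equation}\label{eq:D}
\cD_{\beta,\tau}\rho=\sum_{i=1}^N\int\gamma(\omega)\Big(A_{i,\omega}\rho A_{i,\omega}^\dagger-\tfrac12\{A_{i,\omega}^\dagger A_{i,\omega},\rho\}\Big)d\omega\,.
\end{equation}
This is the Gibbs sampler of Chen, Kastoryano, Brand\~ao and Gily\'en \cite{CKBG}. As $\tau\to\infty$ it converges to the Davies generator $\cD_{\beta,\infty}$ \cite{Dav}, which fixes the Gibbs state $\pi_\beta\propto e^{-\beta H}$. We allow $\tau=\infty$ throughout. As in Glauber dynamics, each site is updated at a rate of order $1$.

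A classical spin glass at low temperature has wells that trap its dynamics for exponentially long times \cite{GJ}. The SYK model is widely expected to behave differently, and its equilibrium properties support this \cite{ACKK,He}. But a trap can have exponentially small Gibbs weight, so it need not be visible in equilibrium. Dynamical results are known only at high temperature \cite{CZZ}, or for a short time from the maximally mixed state \cite{BCD}. To our knowledge, the following questions have remained open.

\begin{question}[Thermalizing from any state]
At a fixed, arbitrarily low temperature, do the energy and the Green's function equilibrate in a time independent of $N$, whatever the initial state?
\end{question}
\begin{question}[Metastable states]
Are there approximately stationary states in which these observables are not thermal?
\end{question}
\begin{question}[Getting stuck while cooling]
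Can the low temperature dynamics be trapped at an energy density above that of the ground state?
\end{question}

We answer all three.
\begin{enumerate}
\item They do. Under the Davies dynamics, the total time that they spend away from equilibrium is bounded, uniformly in $N$ and in the initial state.
\item There are no such states at any temperature.
\item It cannot. At a low enough fixed temperature, the energy comes within a factor $1-\eps$ of the ground state energy in order $1$ time, and never leaves.
\end{enumerate}

The idea of \cite{BGJ} is to follow a pair of one-time observables, and to give up exact equations for them in exchange for differential inequalities that are valid at every point of the state space. Those inequalities rest on estimates, uniform over the sphere, for the injective norms of the derivatives of the Hamiltonian and for traces of its Hessian. Here we follow the energy and the entropy,
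\begin{equation}\label{eq:U}
U_N(t)=(u_N(t),v_N(t))=\Big(\frac{\tr\rho_tH}{N},\ \frac{-\tr\rho_t\log\rho_t}{N}\Big).
\end{equation}
Uniformity over the sphere becomes a bound in operator norm. We obtain such bounds by dominating the fermionic system with a classical $q$-spin glass, to which the tensor estimates of \cite{BGJ} apply. The auxiliary observables that close the inequality are the Green's operators
\begin{equation}\label{eq:G}
G(x,y)=\frac1N\sum_{i=1}^N\psi_i(x)\psi_i(y)\,.
\end{equation}

\subsection{Bounding flows}

We first describe the equilibrium values. For a probability measure $\nu$ on $\R$ and $z>0$, let $m_\nu(z)=\int z(z^2+\omega^2)^{-1}\nu(d\omega)$. The Schwinger--Dyson equations of the model \cite{MS} read
\begin{equation}\label{eq:SD}
\nu(-d\omega)=e^{-\beta\omega}\nu(d\omega)\,,\qquad m_\nu(z)\big(z+m_{\nu^{*(q-1)}}(z)\big)=1\quad\text{for all }z>0\,,
\end{equation}
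where $*$ denotes convolution. They have exactly one solution $\nu_\beta$, and its moments are finite (see \cite{He}; we reprove this in Sections~\ref{sec:comparison}--\ref{sec:rigidity}). The limiting energy density and Green's function of $\pi_\beta$ are
\[
e_\beta=-\frac1{2q}\int\omega\,\nu_\beta(d\omega)\qquad\text{and}\qquad G_\beta(x)=\int e^{\ii\omega x}\nu_\beta(d\omega)\,.
\]

Given a state $\rho$, let $\bar\rho=\int f_\tau(x)^2e^{-\ii xH}\rho\,e^{\ii xH}dx$ be its average over the window of the bath. For $\tau=\infty$, let $\bar\rho$ be the infinite time average. With $|X|^2=X^\dagger X$, we measure the distance from equilibrium by
\begin{equation}\label{eq:Delta}
\Delta(\rho)=\tr\rho\Big(\frac HN-e_\beta\Big)^2+\int e^{-|x|}\tr\bar\rho\,\big|G(0,x)-G_\beta(x)\big|^2dx\,.
\end{equation}
This controls the fluctuations of these observables as well as their means. Our main result is that the free energy decreases at an extensive rate whenever $\Delta$ is not small. Below, $|\cdot|$ applied to a set of times is Lebesgue measure.

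\begin{theorem}\label{thm:flow}
For every $\beta,\eps>0$ there is $\delta>0$ such that, for all large $N$, the following holds with probability at least $1-e^{-N}$. For every $\tau\in[1/\delta,\infty]$, every initial state $\rho_0$, and all $0\le t_1\le t_2$,
\begin{equation}\label{eq:flow}
\Big[v_N-\beta u_N\Big]_{t_1}^{t_2}\ \geq\ \delta\,\big|\{t\in[t_1,t_2]:\Delta(\rho_t)>\eps\}\big|-\frac{\beta(t_2-t_1)}{\tau}\,.
\end{equation}
\end{theorem}

This is the integrated form of the differential inequality $\dot v-\beta\dot u\geq\delta\mathbf 1\{\Delta>\eps\}-\beta/\tau$. The initial state may depend on $H$ in any way.

\subsection{Answers to the three questions}

In the next three theorems, the constants do not depend on $N$, and each conclusion holds with probability at least $1-e^{-N}$ for all large $N$.

\begin{theorem}[Thermalization from every state]\label{thm:thermalize}
For every $\beta,\eps>0$ there are $T_0,\tau_0<\infty$ such that, simultaneously for all initial states:
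\begin{enumerate}
\item If $\tau=\infty$, then $|\{t\geq0:\Delta(\rho_t)>\eps\}|\leq T_0$.
\item If $\tau\in[\tau_0,\infty]$, then in every interval of length at least $T_0$, the times with $\Delta(\rho_t)>\eps$ make up a fraction at most $\eps$.
\end{enumerate}
\end{theorem}

Following Bergamaschi, Chen and Vazirani \cite{BCV}, call a state $\rho$ \emph{$\eta$-metastable} if $\norm{\cD_{\beta,\tau}\rho}_1\leq\eta$ in trace norm.

\begin{theorem}[Metastable states are thermal]\label{thm:metastable}
For every $\beta,\eps>0$ there are $\eta>0$ and $\tau_0<\infty$ such that, for all $\tau\in[\tau_0,\infty]$, every $\eta$-metastable state satisfies $\Delta(\rho)\leq\eps$.
\end{theorem}

\begin{theorem}[Cooling is never trapped]\label{thm:cooling}
For every $\eps\in(0,1)$ and every sufficiently large $\beta$ there are $T_0,\tau_0<\infty$ such that, for all $\tau\in[\tau_0,\infty]$ and all initial states,
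\[
\tr\rho_tH\leq(1-\eps)\,\lambda_{\min}(H)\qquad\text{for all }t\geq T_0\,.
\]
\end{theorem}

\begin{remark}
For finite $\tau$, the Gibbs state is not exactly stationary for \eqref{eq:D}, and the bound in \cite{CKBG} on the error of the fixed point involves the mixing time. Theorem~\ref{thm:metastable} shows that a window of constant length gives the correct energy and Green's function, with no assumption on mixing.
\end{remark}

\begin{remark}\label{rem:scope}
Our results concern the observables in \eqref{eq:Delta}. We do not prove a spectral gap, convergence in trace distance, or convergence of the entropy density. Theorem~\ref{thm:thermalize} bounds the measure of the exceptional times but does not locate them. The constant $\delta$ comes from a compactness argument and is not explicit.
\end{remark}

\subsection{Previous results}

The model is due to Sachdev and Ye \cite{SY} and Kitaev \cite{Kit}. Its real time dynamics is usually studied in physics through the Kadanoff--Baym equations, for special initial states; see, e.g., \cite{EKSS}. On the static side, Anschuetz, Chen, Kiani and King \cite{ACKK} showed that the annealed and quenched free energies agree. The limiting free energy was obtained at high temperature in \cite{GPSZ}, and at all temperatures by He \cite{He}, who identified it with the Schwinger--Dyson prediction. Schmidhuber and Zlokapa \cite{SZ} compute local expectations in the Gibbs state in classical polynomial time at every constant temperature. These works do not address states other than $\pi_\beta$.

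The closest dynamical result is that of Cai, Zhan and Zlokapa \cite{CZZ}, who construct a Gibbs sampler for the SYK model with a spectral gap of order $1$ at sufficiently high temperature. In that range their notion of convergence is stronger than ours, while our theorems cover every temperature. At low energy, Hastings and O'Donnell \cite{HO} and Basso, Chen and Dalzell \cite{BCD} prepare states with a constant fraction of the ground state energy (see also \cite{BKM}); the latter authors do so with a short dissipative evolution. Since \eqref{eq:D} can be simulated efficiently for constant $\tau$ \cite{CKBG}, Theorem~\ref{thm:cooling} improves the fraction to $1-\eps$, from any initial state. The contrast with the classical case is sharp: for the spherical $p$-spin glass, Sellke \cite{Sel} showed that low temperature Langevin dynamics stalls on order $1$ time scales at a threshold energy that falls short of the ground state.

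Several of our steps have precedents. Entropy production for quantum semigroups goes back to Spohn \cite{Spo}. That small entropy production forces approximate local equilibrium is used classically in \cite{CDK,LMRRW}, and for quantum systems in \cite{BCV}; see \cite{CHPZ} for local minima of the energy. Proposition~\ref{prop:dissipation} is a version of this principle. Bounding SYK moments by discarding signs is standard \cite{FTW}, and a comparison with classical dynamics also appears in \cite{CZZ}. Operator growth bounds for the model in Frobenius norm are due to Lucas \cite{Luc}. The new ingredient here is Theorem~\ref{thm:KB}, which holds in operator norm. Apart from textbook facts, the paper is self-contained.

\section{Outline and ideas of proofs}\label{sec:outline}

We explain informally why \eqref{eq:flow} holds, state the two results on which it rests, and then deduce the theorems of the introduction.

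\subsection{Derivation of the differential inequality}

The kernel $G$ has a symmetric and an antisymmetric part, so two relations are needed to determine it. The first holds in every state. Set
\begin{equation}\label{eq:AB}
A(x,y)=\tfrac12\big(G(x,y)+G(y,x)\big)\,,\qquad B(x,y)=\tfrac12\big(G(x,y)^{q-1}+G(y,x)^{q-1}\big)\,.
\end{equation}
Gaussian integration by parts suggests the retarded Kadanoff--Baym equation
\[
\partial_xA(x,y)\approx-\int_y^xB(x,z)A(z,y)\,dz\,.
\]
We prove that its error vanishes in operator norm. This plays the role of the uniform trace estimates of \cite[Theorem 4.5]{BGJ}. We also prove that the $G(x,y)$ asymptotically commute, so that in any sequence of states they converge to a random scalar kernel.

The second relation is the Kubo--Martin--Schwinger (KMS) condition. It holds approximately when $\dot v-\beta\dot u$ is small, and it does so for almost every realization of the random kernel. The KMS condition forces a kernel to depend only on $y-x$, and the two relations then become \eqref{eq:SD}. Since \eqref{eq:SD} has only one solution, $\dot v-\beta\dot u$ can be small only if $\Delta$ is.

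\subsection{Dissipation and rigidity}

For $\phi\in C_c^\infty(\R)$, put
\[
\phi_\beta(\omega)=e^{-\beta\omega}\phi(\omega)\,,\qquad k_\phi(y)=\frac1{2\pi}\int\phi(\omega)e^{-\ii\omega y}d\omega\,,\qquad\psi_i^\phi=\phi(\cL)\psi_i=\int k_\phi(y)\psi_i(y)\,dy\,.
\]
\begin{definition}
The \emph{KMS defect} of a state $\rho$ is
\[
d_\phi(\rho)=\sup_{\norm{Y_1},\ldots,\norm{Y_N}\leq1}\Big|\frac1N\sum_i\tr\rho\,\big(Y_i\,\psi_i^{\phi_\beta}-\psi_i^\phi\,Y_i\big)\Big|\,.
\]
\end{definition}
Since $\pi_\beta\psi_i^\phi=\psi_i^{\phi_\beta}\pi_\beta$, we have $d_\phi(\pi_\beta)=0$. The next result is proved in Section~\ref{sec:entropy}, and is valid for any Hamiltonian.

\begin{proposition}[Dissipation]\label{prop:dissipation}
Let $\tau<\infty$. There is a function $\Pi\geq0$ on invertible states such that:
\begin{enumerate}
\item If $\rho_0$ is invertible, so is $\rho_t$, and $\dot v_N-\beta\dot u_N\geq\Pi(\rho_t)-\beta/\tau$.
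\item For all $\phi\in C_c^\infty(\R)$, we have $d_\phi(\bar\rho)\leq C\big(\sqrt{\Pi(\rho)}+1/\tau\big)$, where $C$ depends only on $\phi$ and $\beta$.
\end{enumerate}
\end{proposition}

Everything specific to the SYK model is in the following theorem, whose proof occupies Sections~\ref{sec:regularity}--\ref{sec:rigidity}.

\begin{theorem}[Rigidity]\label{thm:rigidity}
There are $K=K(q)$ and sets $\cR_N$ of couplings, with $\prob(\cR_N)\geq1-e^{-N}$ for large $N$, such that $\norm H\leq KN$ on $\cR_N$ and the following holds for every $\beta>0$. Let $N\to\infty$ along any sequence, with arbitrary couplings in $\cR_N$. If states $\rho^N$ satisfy $d_\phi(\rho^N)\to0$ for every $\phi\in C_c^\infty(\R)$, then
\[
\tr\rho^N\Big(\frac HN-e_\beta\Big)^2\to0\qquad\text{and}\qquad\tr\rho^N\big|G(0,x)-G_\beta(x)\big|^2\to0\quad\text{for all }x\in\R\,.
\]
Moreover, $e_\beta<0$.
\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:flow}--\ref{thm:cooling}}

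In these proofs the couplings belong to $\cR_N$.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:flow}}}]
We claim that there is $\delta>0$ such that, for all large $N$, all finite $\tau\geq1/\delta$ and all invertible $\rho$, the inequality $\Delta(\rho)>\eps$ implies $\Pi(\rho)\geq\delta$. If not, there are sequences $N\to\infty$, $\tau_N\to\infty$, couplings in $\cR_N$ and states $\rho^N$, with $\Pi(\rho^N)\to0$ and $\Delta(\rho^N)>\eps$. By Proposition~\ref{prop:dissipation}(2), Theorem~\ref{thm:rigidity} applies to $\bar\rho^N$. The energy has the same distribution in $\rho^N$ and $\bar\rho^N$, and $\norm{G(0,x)}\leq1$. So $\Delta(\rho^N)\to0$ by dominated convergence, a contradiction.

The claim and Proposition~\ref{prop:dissipation}(1) give \eqref{eq:flow} for finite $\tau$ and invertible $\rho_0$. At fixed $N$, the quantities $u_N(t)$, $v_N(t)$ and $\Delta(\rho_t)$ are continuous in $\rho_0$ and in $\tau\in(0,\infty]$. Fatou's lemma therefore extends \eqref{eq:flow} to all $\rho_0$ and to $\tau=\infty$.
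\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:thermalize}}}]
Since $0\leq v_N\leq1$ and $|u_N|\leq K$, the left side of \eqref{eq:flow} is at most $M=1+2\beta K$. The exceptional times in an interval of length $T$ thus have measure at most $(M+\beta T/\tau)/\delta$. Assuming as we may that $\eps<1$, both items follow with $T_0=2M/(\delta\eps)$ and $\tau_0=(1+2\beta/\eps)/\delta$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:metastable}}}]
Assume $\eps<1$, and take $T_0,\tau_0$ from Theorem~\ref{thm:thermalize} with $\eps/2$ in place of $\eps$. We can write $\Delta(\rho)=\tr\rho Z$ with $\norm Z\leq C_0:=(K+|e_\beta|)^2+8$. The semigroup contracts the trace norm, so an $\eta$-metastable $\rho_0$ satisfies $|\Delta(\rho_t)-\Delta(\rho_0)|\leq C_0\eta t$. Let $\eta=\eps/(2C_0T_0)$. Some $t\leq T_0$ has $\Delta(\rho_t)\leq\eps/2$, and hence $\Delta(\rho_0)\leq\eps$.
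\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:cooling}}}]
Let $\lambda=\lambda_{\min}(H)/N$, $\eta=\min(\eps|e_1|/10,1/2)$ and $\beta\geq1/\eta$. Applied to Gibbs states, Theorem~\ref{thm:rigidity} shows that $\tr\pi_bH/N\to e_b$ uniformly on $\cR_N$, for each $b>0$. The Gibbs variational principle gives $\tr\pi_\beta H/N\leq\lambda+1/\beta$. So for large $N$,
\[
\lambda\leq e_1/2<0\qquad\text{and}\qquad e_\beta\leq\lambda+2\eta\,.
\]
Take $T_0,\tau_0$ from Theorem~\ref{thm:thermalize} with $\eta^2$ in place of $\eps$, and increase $\tau_0$ so that $T_0/\tau_0\leq\eta$. For any $t\geq T_0$ there is $t'\in[t-T_0,t]$ with $\Delta(\rho_{t'})\leq\eta^2$, and thus $u_N(t')\leq e_\beta+\eta$. By \eqref{eq:flow},
\[
u_N(t)\leq u_N(t')+\frac1\beta+\frac{T_0}\tau\leq\lambda+5\eta\leq(1-\eps)\lambda\,.\qedhere
\]
\end{proof}

\section{Entropy production and the KMS condition}\label{sec:entropy}

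In this section we prove Proposition~\ref{prop:dissipation}. Write $f=f_\tau$, so that $\norm f_2=1$ and $\norm{f'}_2=1/\tau$. By Plancherel's theorem, for any operator $X$,
\begin{equation}\label{eq:plancherel}
\Big\|\int X[\omega]^\dagger X[\omega]\,d\omega\Big\|\leq\norm X^2,\qquad\Big\|\int X[\omega]X[\omega]^\dagger\,d\omega\Big\|\leq\norm X^2.
\end{equation}
Let $\rho$ have eigenvalues $p_a>0$, and take matrix entries in its eigenbasis. To each $(i,\omega,a,b)$ attach
\[
w=|(A_{i,\omega})_{ba}|^2,\qquad\xi=\gamma(\omega)p_a\,,\qquad\xi'=\gamma(-\omega)p_b\,.
\]
Writing $\sum^*$ for $\frac1N\sum_i\int d\omega\sum_{a,b}$, we define
\[
\Pi(\rho)=\tfrac12\sum\nolimits^*w\,(\xi-\xi')\log(\xi/\xi')\geq0\,.
\]

\begin{proof}[\textbf{\emph{Proof of item (1)}}]
We have $\rho_t\geq e^{-tV}\rho_0e^{-tV}$ for $V=\frac12\sum_i\int\gamma A_{i,\omega}^\dagger A_{i,\omega}d\omega$, so $\rho_t$ is invertible. Directly from \eqref{eq:D},
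\[
\dot v_N=\sum\nolimits^*w\,\xi\log\frac{p_a}{p_b}\,,\qquad\dot u_N=\frac1N\sum_i\int\gamma(\omega)\operatorname{Re}\tr\big(\rho_tA_{i,\omega}^\dagger[H,A_{i,\omega}]\big)d\omega\,.
\]
Integrating by parts in $x$ gives $[H,A_{i,\omega}]=\omega A_{i,\omega}+\ii A'_{i,\omega}$, where $A'_{i,\omega}$ is defined with $f'$ in place of $f$. By Cauchy--Schwarz and Plancherel, it follows that $|\dot u_N-\sum^*w\,\xi\,\omega|\leq1/\tau$. Since $\gamma(\omega)=e^{-\beta\omega}\gamma(-\omega)$,
\[
\dot v_N-\beta\dot u_N\geq\sum\nolimits^*w\,\xi\log(\xi/\xi')-\beta/\tau\,.
\]
As $A_{i,-\omega}=A_{i,\omega}^\dagger$, the map $(\omega,a,b)\mapsto(-\omega,b,a)$ preserves $w$ and exchanges $\xi$ with $\xi'$. The last sum is therefore $\Pi(\rho_t)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of item (2)}}]
Let $\norm{Y_i}\leq1$, $h(\omega)=\phi(\omega)/\gamma(-\omega)$ and $Z_{i,\omega}=h(\omega)Y_i[-\omega]$. Then $h\gamma=\phi_\beta$, and
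\[
\frac1N\sum_i\int\tr\rho\Big(\phi_\beta(\omega)Y_i[-\omega]A_{i,\omega}-\phi(\omega)A_{i,\omega}Y_i[-\omega]\Big)d\omega=\sum\nolimits^*(Z_{i,\omega})_{ab}(A_{i,\omega})_{ba}(\xi-\xi')\,.
\]
Apply Cauchy--Schwarz and the inequality $(\xi-\xi')^2\leq\frac12(\xi+\xi')\cdot(\xi-\xi')\log(\xi/\xi')$. By \eqref{eq:plancherel} and $\gamma\leq1$, the right side is bounded in absolute value by
\[
\sqrt{2\Pi(\rho)}\,\Big(\sum\nolimits^*|(Z_{i,\omega})_{ab}|^2\,\frac{p_a+p_b}2\Big)^{1/2}\leq\sqrt{2\Pi(\rho)}\,\norm h_\infty\,.
\]
To evaluate the left side, note that
\[
\int\phi(\omega)A_{i,\omega}Y_i[-\omega]\,d\omega=\iint f(x)f(x+y)k_\phi(y)\,\psi_i(x+y)Y_i(x)\,dx\,dy\,.
\]
Since $\norm{f(\cdot+y)-f}_2\leq|y|/\tau$, replacing $f(x+y)$ by $f(x)$ changes this by at most $\tau^{-1}\int|y\,k_\phi(y)|dy$ in norm. After the replacement, its expectation in $\rho$ is $\tr\bar\rho\,\psi_i^\phi Y_i$. In the same way the other term gives $\tr\bar\rho\,Y_i\psi_i^{\phi_\beta}$, up to $O(1/\tau)$.
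\end{proof}

\section{Regularity theory for the SYK model}\label{sec:regularity}

We need two estimates in operator norm. The first controls nested commutators with $H$. The second controls the error in one Gaussian integration by parts. To state it, let $\partial_I=\partial/\partial g_I$ and
\begin{equation}\label{eq:E}
F_I(y)=\frac\sigma N\sum_{i\in I}\{\Psi_I\psi_i,\psi_i(y)\}\,,\qquad\cE(y)=\sum_I(g_I-\partial_I)F_I(y)\,.
\end{equation}
Define $F_{I,n}$ and $\cE_n$ by the same formulas with $\cL^n\psi_i$ in place of $\psi_i(y)$, so that $\cE(y)=\sum_n(\ii y)^n\cE_n/n!$.

\begin{theorem}[Regularity]\label{thm:regularity}
There are $K=K(q)$ and $n_N\to\infty$ such that the set $\cR_N$ of couplings for which
\begin{align}
\norm{\cL^n\psi_l}&\leq K^nn!&&\text{for all }n\geq0\text{ and }l\in[N],\label{eq:R1}\\
\norm{\cE_n}&\leq N^{-1/4}&&\text{for all }n\leq n_N,\label{eq:R2}
\end{align}
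has probability at least $1-e^{-N}$ for all large $N$.
\end{theorem}

Let $\Lambda X=\frac1N\sum_j\psi_jX\psi_j$. The anticommutation relations give
\begin{equation}\label{eq:Lambda}
\Lambda\psi_S=(-1)^{|S|}\Big(1-\frac{2|S|}N\Big)\psi_S\,,\qquad\text{and hence}\qquad\frac1N\sum_j\psi_j\,\cL\psi_j=-2q\,\frac HN\,.
\end{equation}
In particular, \eqref{eq:R1} with $n=1$ implies $\norm H\leq KN/(2q)$.

In this section $C$ denotes constants depending only on $q$, and $C_n$ constants that may also depend on $n$.

\subsection{Comparison with a classical spin glass}

\begin{lemma}\label{lem:majorant}
Let $X=\sum_\alpha c_\alpha P_\alpha U_\alpha$ be a finite sum, with $c_\alpha$ scalars, $P_\alpha$ monomials in independent standard Gaussians, and $U_\alpha$ unitary matrices of size $2^{N/2}$. Let $\bar X$ be a real polynomial whose coefficients are at least those of $\sum_\alpha|c_\alpha|P_\alpha$. Then $\E\norm X^{2p}\leq2^{N/2}\,\E\bar X^{2p}$ for every integer $p\geq1$.
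\end{lemma}
\begin{proof}
Expand $\E\tr(X^\dagger X)^p$. Each product of monomials has nonnegative expectation, and each product of unitaries has trace at most $2^{N/2}$ in absolute value.
\end{proof}

We call $\bar X$ a \emph{majorant} of $X$. Our majorants are built from the coupling tensor of a classical $q$-spin glass. Let $\sJ_{i_1\ldots i_q}=\sigma g_{\{i_1,\ldots,i_q\}}$ when the indices are distinct, and let it vanish otherwise. Its normalized injective norm is
\[
\sK=N^{(q-2)/2}\sup_{|w_1|=\cdots=|w_q|=1}\sJ(w_1,\ldots,w_q)\,.
\]
As in \cite[Lemma 4.7]{BGJ},
\begin{equation}\label{eq:injective}
\norm\sK_{L^p}\leq C\big(1+\sqrt{p/N}\big)\qquad\text{for all }p\geq1\,.
\end{equation}
Indeed, each $\sJ(w_1,\ldots,w_q)$ is a centered Gaussian of variance at most $q!\,\sigma^2$. The supremum is at most twice the maximum over a product of $1/(2q)$-nets, which has at most $C^N$ points. Now use a union bound and $\sigma N^{(q-2)/2}\leq CN^{-1/2}$.

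By a \emph{tree} we mean $d\geq1$ vertices with $q$ legs each, in which $d-1$ pairs of legs are joined into edges so as to connect the vertices. The other $d(q-2)+2$ legs are \emph{open}. A \emph{labelling} assigns an index in $[N]$ to each edge and each open leg. Its weight is the product, over the vertices, of the entry of $\sJ$ given by the $q$ incident labels. If two open legs of $T$ are marked, let $M^T_{ij}$ be the total weight of the labellings that give them the labels $i$ and $j$. This is a polynomial in $g$ with nonnegative coefficients.

The unmarked open legs are contracted with the all-ones vector, of norm $\sqrt N$. Bounding one vertex at a time by the injective norm, starting from the leaves, we find that the $N\times N$ matrix $M^T$ satisfies
\begin{equation}\label{eq:tree}
\norm{M^T}\leq\sK^d\,.
\end{equation}

Next we expand $\cL^n\psi_l$. The commutator $[\Psi_I,\psi_S]$ is $2\Psi_I\psi_S$ if $|I\cap S|$ is odd, and zero otherwise. Thus
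\begin{equation}\label{eq:expansion}
\cL^n\psi_l=(2\sigma)^n\sum g_{I_1}\cdots g_{I_n}\,\Psi_{I_n}\cdots\Psi_{I_1}\psi_l\,.
\end{equation}
The sum runs over the \emph{admissible} sequences: those for which $|I_k\cap S_{k-1}|$ is odd for all $k$, where $S_0=\{l\}$ and $S_k=S_{k-1}\triangle I_k$. Each term is a multiple of $\psi_{S_n}$, and $|S_n|$ is odd and at most $1+n(q-2)$.

For $n\geq1$, let $\cT_n$ be the family of trees with vertices $1,\ldots,n$, grown as follows. The first leg of vertex $1$ stays open and is called the root. For $k\geq2$, the first leg of vertex $k$ is joined to an open leg, other than the root, of the tree already grown. Then $|\cT_n|\leq q^nn!$, and each such tree has at most $qn$ open legs other than the root.

\begin{lemma}\label{lem:encoding}
For each admissible sequence there is a labelled tree in $\cT_n$ such that the root has label $l$, vertex $k$ is incident to the set of labels $I_k$, and each element of $S_n$ labels an open leg other than the root.
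\end{lemma}
\begin{proof}
For $n=1$, label the other legs by $S_1=I_1\setminus\{l\}$. Given the tree for $k-1$, pick $j\in I_k\cap S_{k-1}$. Join vertex $k$ to an open leg labelled $j$, other than the root, and label its remaining legs by $I_k\setminus\{j\}$. The property persists because $S_k\subset(S_{k-1}\cup I_k)\setminus\{j\}$.
\end{proof}

The labelled tree determines the sequence, and its weight is $\sigma^ng_{I_1}\cdots g_{I_n}$.

\subsection{Proof of \eqref{eq:R1}}

Let $1\leq n\leq N$ and $X=\cL^n\psi_l$. A direct majorant for $X$ would lose a factor $\sqrt N$, so we use instead $\norm X^2\leq\norm Y$, where $Y=\{X^\dagger,X\}$. Odd monomials with disjoint supports anticommute. Hence, when \eqref{eq:expansion} is inserted in $Y$, only pairs of sequences with $S_n\cap S_n'\neq\emptyset$ contribute.

For such a pair, take the two trees of Lemma~\ref{lem:encoding} and join two open legs, other than the roots, that carry a common label. This gives a labelled tree with $2n$ vertices, in which we mark the two roots. Consequently $Y$ has the majorant $\bar Y=2\cdot4^n\sum_TM^T_{ll}$, where the sum has at most $(q^nn!\cdot qn)^2$ terms. By \eqref{eq:tree}, $|\bar Y|\leq(C^nn!)^2\sK^{2n}$.

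Take $p=\lceil N/n\rceil$, so that $N\leq np\leq2N$. By Markov's inequality, Lemma~\ref{lem:majorant} and \eqref{eq:injective},
\[
\prob\big(\norm X>K^nn!\big)\leq2^{N/2}(C/K)^{4np}\leq e^{-3N}
\]
for $K$ large. A union bound gives \eqref{eq:R1} for all $n,l\leq N$, outside an event of probability $N^2e^{-3N}$. On the complement, $\norm\cL\leq2\norm H\leq KN/q$ by \eqref{eq:Lambda}. So for $n>N$ we also have $\norm{\cL^n\psi_l}\leq(Kn/e)^n\leq K^nn!$. \qed

\subsection{Proof of \eqref{eq:R2}}

Let $g'$ be an independent copy of $g$. The following decoupling inequality is a standard consequence of Gaussian rotation invariance.

\begin{lemma}\label{lem:decoupling}
If $(F_I)$ are matrix-valued polynomials in $g$ of degree at most $n$, then for all $p\geq1$,
\[
\Big(\E\Big\|\sum_I(g_I-\partial_I)F_I(g)\Big\|^p\Big)^{1/p}\leq C_n\Big(\E\Big\|\sum_Ig_I'F_I(g)\Big\|^p\Big)^{1/p}.
\]
\end{lemma}
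\begin{proof}
For $a\in[0,1]$ and $b=\sqrt{1-a^2}$, let $P_aF(g)=\E_{g'}F(ag+bg')$. Integrating by parts in $g'$,
\[
\E_{g'}\sum_I(bg_I-ag_I')F_I(ag+bg')=b\sum_I(g_I-\partial_I)P_aF_I(g)\,.
\]
The pair $(ag+bg',bg-ag')$ has the law of $(g,g')$. By Jensen's inequality, the claim therefore holds with $P_aF_I$ on the left and with constant $1/b$. Finally, the Hermite expansion shows that $P_aF_I$ is a polynomial of degree at most $n$ in $a$, equal to $F_I$ at $a=1$. Now interpolate from $n+1$ fixed values of $a$ in $[0,\frac12]$.
\end{proof}

We have $\cE_0=0$, so let $n\geq1$ and insert \eqref{eq:expansion} in $\sum_Ig_I'F_{I,n}$. The operator $\Psi_I\psi_i$ is a multiple of the odd monomial $\psi_{I\setminus\{i\}}$. A term can thus be nonzero only if some $j\in I\setminus\{i\}$ belongs to $S_n$, in which case $j$ labels an open leg of the tree of Lemma~\ref{lem:encoding}. We obtain the majorant
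\[
\frac{2^{n+1}}N\sum_TZ^T,\qquad Z^T=\sigma\sum_Ig_I'\sum_{i,j\in I,\ i\neq j}M^T_{ij}\,,
\]
where $T$ ranges over $\cT_n$, with the root and one other open leg marked. Given $g$, the variable $Z^T$ is a centered Gaussian. By Cauchy--Schwarz and \eqref{eq:tree}, its variance is at most
\[
\sigma^2q^2N^{q-2}\sum_{i,j}(M^T_{ij})^2\leq C\norm{M^T}^2\leq C\,\sK^{2n}.
\]
So $\|Z^T\|_{L^{2N}}\leq C_n\sqrt N$ by \eqref{eq:injective}. Lemmas~\ref{lem:majorant} and~\ref{lem:decoupling} now give
\[
\big(\E\norm{\cE_n}^{2N}\big)^{1/2N}\leq C_nN^{-1/2}.
\]
Choose $n_N\leq N$ tending to infinity so slowly that, for large $N$, $C_n\leq N^{1/8}$ for all $n\leq n_N$. Then \eqref{eq:R2} fails with probability at most $N\cdot N^{-N/4}$. This completes the proof of Theorem~\ref{thm:regularity}. \qed

\section{Quasi-autonomy and tightness of the Green's operators}\label{sec:KB}

From now on, $N\to\infty$ along a fixed sequence, with arbitrary couplings in $\cR_N$. We write $X\approx Y$ if $\norm{X-Y}\to0$, uniformly in any site indices and locally uniformly in any real time arguments. Recall $A$ and $B$ from \eqref{eq:AB}.

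\begin{theorem}\label{thm:KB}
The operators $G(x,y)$ satisfy $[G(x,y),G(x',y')]\approx0$ and
\begin{equation}\label{eq:KB}
\partial_xA(x,y)\approx-\int_y^xB(x,z)A(z,y)\,dz\,.
\end{equation}
\end{theorem}

By \eqref{eq:R1}, $\norm{\psi_l(z)}\leq2$ on the strip $|\operatorname{Im}z|<1/(2K)$. This lets us pass from Taylor coefficients to all real times, using a form of Vitali's theorem.

\begin{lemma}\label{lem:vitali}
Let $\Phi_N$ be matrix-valued holomorphic functions on this strip, locally bounded in norm uniformly in $N$. If $\|\Phi_N^{(n)}(0)\|\to0$ for each $n$, then $\norm{\Phi_N}\to0$ locally uniformly.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are points $z_N$ in a compact set and linear functionals $\ell_N$ of norm one with $|\ell_N\Phi_N(z_N)|\geq c>0$. By Montel's theorem, $\ell_N\Phi_N$ has a nonzero holomorphic limit point. All its derivatives vanish at $0$, which is impossible.
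\end{proof}

\subsection{Contracting a pair of indices}

\begin{lemma}\label{lem:locality}
We have $\frac1N\sum_j\{\psi_j(y),\psi_l(x)\}^2\approx0$.
\end{lemma}
\begin{proof}
By conjugation we may take $y=0$. Since $\psi_l(x)^2=1$, the sum then equals $\{(1+\Lambda)\psi_l(x),\psi_l(x)\}$. By Lemma~\ref{lem:vitali}, it suffices to show that $(1+\Lambda)\cL^n\psi_l\approx0$ for each $n$.

By \eqref{eq:Lambda}, the map $\mathcal N=\frac N2(1+\Lambda)$ multiplies an odd monomial by its degree. Also $e^{-m\mathcal N}$ contracts the operator norm for $m\geq0$, because $\Lambda$ does. Let $D=1+n(q-2)$, and solve the Vandermonde system $\sum_{m=0}^Dc_me^{-mk}=k$ for $0\leq k\leq D$. Then $\mathcal N=\sum_mc_me^{-m\mathcal N}$ on odd polynomials of degree at most $D$. Hence
\[
\norm{(1+\Lambda)\cL^n\psi_l}\leq\frac2N\sum_m|c_m|\,K^nn!\to0\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:contraction}
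Let $X$ be a product of $k$ factors of the form $\psi_l(x')$ and a fixed number of factors of the form $G(x',y')$. Then
\[
\frac1N\sum_j\psi_j(x)X\psi_j(y)\approx(-1)^kG(x,y)X\approx(-1)^kXG(x,y)\,.
\]
\end{lemma}
\begin{proof}
Each $G$ is an average of products of two fermions, and $\approx$ is uniform in the indices. So we may assume that there are no factors $G$. Move $\psi_j(y)$ to the left through $X$. This produces $(-1)^kG(x,y)X$ and $k$ error terms of the form $\pm\frac1N\sum_j\psi_j(x)X'V_jX''$. Here $V_j=\{\psi_j(y),\psi_l(x')\}$ is Hermitian, and $X',X''$ are unitaries that do not depend on $j$. By the operator Cauchy--Schwarz inequality, each error term has norm at most $\|\frac1N\sum_jV_j^2\|^{1/2}$, which vanishes by Lemma~\ref{lem:locality}. Moving $\psi_j(x)$ to the right instead gives the second form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KB}}

The commutation relation is Lemma~\ref{lem:contraction} with $X=G(x',y')$. For \eqref{eq:KB}, we may conjugate so that $x=0$. Since $\cL\psi_i=2\sigma\sum_{I\ni i}g_I\Psi_I\psi_i$, we have $\partial_xA(0,y)=\ii\sum_Ig_IF_I(y)$. Duhamel's formula gives $\partial_I\psi_i(y)=\ii\sigma\int_0^y[\Psi_I(z),\psi_i(y)]dz$. Therefore, by \eqref{eq:E},
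\begin{equation}\label{eq:IBP}
\partial_xA(0,y)=\ii\,\cE(y)-\int_0^yQ(z,y)\,dz\,,\qquad Q(z,y)=\frac{\sigma^2}N\sum_I\sum_{i\in I}\big\{\Psi_I\psi_i,[\Psi_I(z),\psi_i(y)]\big\}.
\end{equation}
This identity holds for complex $y$ too. On the strip, $\partial_xA(0,y)$ and $Q$ are bounded uniformly in $N$, the latter because $\frac{\sigma^2}Nq\binom Nq\leq\frac14$. So $\cE$ is locally bounded there, uniformly in $N$. By \eqref{eq:R2} and Lemma~\ref{lem:vitali}, $\cE(y)\approx0$.

It remains to compute $Q$. Let $r=q-1$, which is odd. If $I=\{i,j_1,\ldots,j_r\}$ and $W=\psi_{j_1}\cdots\psi_{j_r}$, then $\Psi_I=cW\psi_i$ with $|c|=1$. The operator $\Psi_I\psi_i=cW$ is anti-Hermitian, so it also equals $-\bar cW^\dagger$. Thus
\[
Q(z,y)\approx-\frac1{4N^q}\sum_{j_1,\ldots,j_r}\sum_i\big\{W^\dagger,[W(z)\psi_i(z),\psi_i(y)]\big\}\,,
\]
where we have added the $O(N^{q-1})$ tuples with a repeated index, each of norm at most $4$. We sum over $i$ first. By Lemma~\ref{lem:contraction},
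\[
\frac1N\sum_i[W(z)\psi_i(z),\psi_i(y)]\approx W(z)G(z,y)+W(z)G(y,z)=2\,W(z)A(z,y)\,.
\]
In both $W^\dagger W(z)A$ and $W(z)AW^\dagger$ the indices $j_1,\ldots,j_r$ appear in nested pairs. Applying Lemma~\ref{lem:contraction} to these from the innermost outward gives
\[
\frac1{N^r}\sum_{j_1,\ldots,j_r}\{W^\dagger,W(z)A(z,y)\}\approx\big(G(0,z)^r+G(z,0)^r\big)A(z,y)\,.
\]
Hence $Q(z,y)\approx-B(0,z)A(z,y)$, and \eqref{eq:IBP} becomes \eqref{eq:KB} at $x=0$. \qed

\subsection{Limit points}\label{subsec:limits}

Consider the $C^*$-algebra of bounded sequences $(X_N)$ of matrices, modulo those that tend to zero in norm. Let $\mathfrak C$ be the unital $C^*$-subalgebra generated by the $G(x,y)$. Since $G(x,y)^\dagger=G(y,x)$, Theorem~\ref{thm:KB} shows that $\mathfrak C$ is commutative. By \eqref{eq:R1}, each derivative of $G$ in $(x,y)$ is bounded in norm, uniformly in $N$, $x$ and $y$. So $\mathfrak C$ is separable, and it contains the derivatives of $G$ and its integrals against integrable functions. In particular, by \eqref{eq:Lambda}, it contains
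\begin{equation}\label{eq:energy}
\frac HN=\frac{\ii}{2q}\,\partial_yG(0,0)\,.
\end{equation}

By Gelfand's theorem, $\mathfrak C=C(\Omega)$ for a compact metrizable space $\Omega$. Evaluating $G(x,y)$ at a point of $\Omega$ gives a scalar kernel $\sG(x,y)$, which determines the point, and we identify the two. Every $\sG\in\Omega$ is smooth, bounded and positive definite, with $\sG(x,x)=1$. By \eqref{eq:KB}, it satisfies exactly
\begin{equation}\label{eq:KBlimit}
\partial_x\operatorname{Re}\sG(x,y)=-\int_y^x\operatorname{Re}\big[\sG(x,z)^{q-1}\big]\operatorname{Re}\sG(z,y)\,dz\,.
\end{equation}
Finally, for any states $\rho^N$, there are a subsequence and a probability measure $\mu$ on $\Omega$ such that $\tr\rho^NX_N\to\int X\,d\mu$ for all $X\in\mathfrak C$. We call $\mu$ a \emph{limit point} of $(\rho^N)$.

\section{Comparison theory for the limiting equations}\label{sec:comparison}

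We now show that at most one kernel satisfies both \eqref{eq:KBlimit} and the KMS condition.

\begin{lemma}\label{lem:stationary}
Let $\sG\in\Omega$, and suppose that for all $x\in\R$ and $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:KMS}
\int k_{\phi_\beta}(y)\,\sG(x,y)\,dy=\int k_\phi(y)\,\sG(y,x)\,dy\,.
\end{equation}
Then $\sG(x,y)=\int e^{\ii\omega(y-x)}\nu(d\omega)$, where $\nu$ solves \eqref{eq:SD} and has finite moments.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the distributional Fourier transform of $\sG$, normalized so that
\[
\Gamma(\phi\otimes\phi')=\iint k_\phi(x)k_{\phi'}(y)\sG(x,y)\,dx\,dy\,.
\]
By \eqref{eq:KMS}, $\Gamma(\phi\otimes\phi'_\beta)=\Gamma(\phi'\otimes\phi)$. Using this twice gives $\Gamma(\phi_\beta\otimes\phi'_\beta)=\Gamma(\phi\otimes\phi')$, that is, $(1-e^{-\beta(\omega+\omega')})\Gamma=0$. The function $s/(1-e^{-\beta s})$ is smooth, so $(\omega+\omega')\Gamma=0$. This says that $\sG(x,y)$ depends only on $y-x$.

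Bochner's theorem now provides a probability measure $\nu$, whose moments are finite because $\sG$ is smooth. At $x=0$, \eqref{eq:KMS} reads $\int e^{-\beta\omega}\phi(\omega)\nu(d\omega)=\int\phi(-\omega)\nu(d\omega)$, which is the first equation in \eqref{eq:SD}.

For the second, let $a(x)=\int\cos(\omega x)\,\nu(d\omega)$ and $b(x)=\int\cos(\omega x)\,\nu^{*(q-1)}(d\omega)$. Then \eqref{eq:KBlimit} with $y=0$ reads $a'(x)=-\int_0^xb(x-z)a(z)\,dz$, and $a(0)=1$. The Laplace transforms of $a$ and $b$ are $m_\nu$ and $m_{\nu^{*(q-1)}}$, so $z\,m_\nu(z)-1=-m_{\nu^{*(q-1)}}(z)\,m_\nu(z)$.
\end{proof}

The next lemma is known \cite{He}. We include a short proof, because this is the step that rules out a glassy phase.

\begin{lemma}\label{lem:unique}
For each $\beta>0$, at most one probability measure solves \eqref{eq:SD}.
\end{lemma}
\begin{proof}
For a solution $\nu$, let $h(s)=\int e^{-s\omega}\nu(d\omega)$ on $[0,\beta]$. By the first equation and convexity, $h(s)=h(\beta-s)\in(0,1]$. Let $z_n=(2n+1)\pi/\beta$ for $n\geq0$. Using the first equation again,
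\[
\int_0^\beta h(s)\sin(z_ns)\,ds=\int\frac{z_n(1+e^{-\beta\omega})}{z_n^2+\omega^2}\,\nu(d\omega)=2\,m_\nu(z_n)\,.
\]
The other sine coefficients of $h$ on $[0,\beta]$ vanish by symmetry. The measure $\nu^{*(q-1)}$ also satisfies the first equation, so the same holds for it, with $h^{q-1}$ in place of $h$.

Now take two solutions, and write $m_j=m_{\nu_j}$ and $\tilde m_j=m_{\nu_j^{*(q-1)}}$. The second equation gives $m_1-m_2=-m_1m_2(\tilde m_1-\tilde m_2)$. By Parseval's identity,
\[
\int_0^\beta(h_1-h_2)(h_1^{q-1}-h_2^{q-1})\,ds=-\frac8\beta\sum_{n\geq0}m_1(z_n)\,m_2(z_n)\big(\tilde m_1(z_n)-\tilde m_2(z_n)\big)^2\leq0\,.
\]
The integrand is positive wherever $h_1\neq h_2$. So $h_1=h_2$ on $[0,\beta]$, and hence $\nu_1=\nu_2$.
\end{proof}

\section{Proof of rigidity}\label{sec:rigidity}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:rigidity}}}]
Take $K$ and $\cR_N$ from Theorem~\ref{thm:regularity}. Let $(\rho^N)$ have vanishing KMS defects, and let $\mu$ be any of its limit points. Fix $x$ and $\phi$, and let $X$ be a finite, possibly empty, product of Green's operators. We test the KMS defect with $Y_i=X\psi_i(x)$, which has norm at most $1$. The two terms are
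\begin{align*}
\frac1N\sum_iY_i\,\psi_i^{\phi_\beta}&=X\int k_{\phi_\beta}(y)\,G(x,y)\,dy\,,\\
\frac1N\sum_i\psi_i^\phi\,Y_i&=\int k_\phi(y)\,\frac1N\sum_i\psi_i(y)X\psi_i(x)\,dy\approx X\int k_\phi(y)\,G(y,x)\,dy\,,
\end{align*}
where the last step uses Lemma~\ref{lem:contraction} and dominated convergence. Let $R\in C(\Omega)$ be the difference of the two sides of \eqref{eq:KMS}. Since $d_\phi(\rho^N)\to0$, we get $\int XR\,d\mu=0$. The products $X$ span a dense subspace of $C(\Omega)$, so $R$ vanishes on the support of $\mu$.

As $x$ and $\phi$ were arbitrary, every kernel in the support of $\mu$ satisfies \eqref{eq:KMS}, and so is given by a solution of \eqref{eq:SD}, by Lemma~\ref{lem:stationary}. The Gibbs states have zero KMS defect, so this proves in particular that a solution $\nu_\beta$ exists and has finite moments. It is unique by Lemma~\ref{lem:unique}.

Consequently, $\mu$ is the point mass at $\sG(x,y)=G_\beta(y-x)$. At that point $H/N$ takes the value $e_\beta$, by \eqref{eq:energy}. The elements $(H/N-e_\beta)^2$ and $|G(0,x)-G_\beta(x)|^2$ of $\mathfrak C$ thus integrate to zero under every limit point, which proves the two limits.

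Finally, the first equation in \eqref{eq:SD} gives
\[
\int\omega\,\nu_\beta(d\omega)=\frac12\int\omega\,(1-e^{-\beta\omega})\,\nu_\beta(d\omega)\,.
\]
This is positive unless $\nu_\beta$ is the point mass at $0$, which does not satisfy the second equation. Hence $e_\beta<0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACKK} E.~R. Anschuetz, C.-F. Chen, B.~T. Kiani, and R.~King. Strongly interacting fermions are non-trivial yet non-glassy. arXiv:2406.15699.

\bibitem{BCD} J.~Basso, C.-F. Chen, and A.~M. Dalzell. Optimizing random local Hamiltonians by dissipation. arXiv:2411.02578.

\bibitem{BKM} A.~Basu, P.~K. Kothari, and S.~Midha. Sharp bounds on ground state energy of the SYK model. arXiv:2607.27185.

\bibitem{BGJ} G.~Ben Arous, R.~Gheissari, and A.~Jagannath. Bounding flows for spherical spin glass dynamics. \emph{Comm. Math. Phys.} 373, 2020. arXiv:1808.00929.

\bibitem{BCV} T.~Bergamaschi, C.-F. Chen, and U.~Vazirani. A structural theory of quantum metastability: Markov properties and area laws. arXiv:2510.08538.

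\bibitem{CZZ} Y.~Cai, Y.~Zhan, and A.~Zlokapa. Fast mixing of the SYK model at high temperatures. arXiv:2610.05953.

\bibitem{CHPZ} C.-F. Chen, H.-Y. Huang, J.~Preskill, and L.~Zhou. Local minima in quantum systems. In \emph{Proc. STOC}, 2024.

\bibitem{CKBG} C.-F. Chen, M.~J. Kastoryano, F.~G.~S.~L. Brand\~ao, and A.~Gily\'en. Quantum thermal state preparation. arXiv:2303.18224.

\bibitem{CDK} L.~F. Cugliandolo, D.~S. Dean, and J.~Kurchan. Fluctuation-dissipation theorems and entropy production in relaxational systems. \emph{Phys. Rev. Lett.} 79, 1997.

\bibitem{Dav} E.~B. Davies. Markovian master equations. \emph{Comm. Math. Phys.} 39, 1974.

\bibitem{EKSS} A.~Eberlein, V.~Kasper, S.~Sachdev, and J.~Steinberg. Quantum quench of the Sachdev--Ye--Kitaev model. \emph{Phys. Rev. B} 96, 2017.

\bibitem{FTW} R.~Feng, G.~Tian, and D.~Wei. Spectrum of SYK model. \emph{Peking Math. J.} 2, 2019.

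\bibitem{GPSZ} D.~Gamarnik, F.~Pernice, A.~Schmidhuber, and A.~Zlokapa. The free energy limit of the SYK model at high temperature. arXiv:2605.02768.

\bibitem{GJ} R.~Gheissari and A.~Jagannath. On the spectral gap of spherical spin glass dynamics. arXiv:1608.06609.

\bibitem{HO} M.~B. Hastings and R.~O'Donnell. Optimizing strongly interacting fermionic Hamiltonians. In \emph{Proc. STOC}, 2022.

\bibitem{He} Y.~He. Free energy and spectral edge of the SYK model. arXiv:2607.18998.

\bibitem{Kit} A.~Kitaev. A simple model of quantum holography. Talks at KITP, 2015.

\bibitem{LMRRW} K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman, and D.~X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. In \emph{Proc. FOCS}, 2024.

\bibitem{Luc} A.~Lucas. Non-perturbative dynamics of the operator size distribution in the Sachdev--Ye--Kitaev model. \emph{J. Math. Phys.} 61, 2020.

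\bibitem{MS} J.~Maldacena and D.~Stanford. Remarks on the Sachdev--Ye--Kitaev model. \emph{Phys. Rev. D} 94, 2016.

\bibitem{SY} S.~Sachdev and J.~Ye. Gapless spin-fluid ground state in a random quantum Heisenberg magnet. \emph{Phys. Rev. Lett.} 70, 1993.

\bibitem{SZ} A.~Schmidhuber and A.~Zlokapa. Polynomial-time classical algorithms for mean-field models up to the glass transition. arXiv:2610.06807.

\bibitem{Sel} M.~Sellke. The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses. arXiv:2305.07956.

\bibitem{Spo} H.~Spohn. Entropy production for quantum dynamical semigroups. \emph{J. Math. Phys.} 19, 1978.

\end{thebibliography}
\end{document}
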